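# Isolating a parity base: general matching and linear matroid parity in $O(\log^2 n)$ space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derandomize the Isolation Lemma for linear matroid parity with $O(\log^2 m)$ random bits, over every field. This puts linear matroid parity in quasi-NC and gives quasipolynomial hitting sets for symbolic matrices with alternating coefficients of rank two. For perfect matching in general graphs, it improves the Svensson–Tarnawski bound from $n^{O(\log^2 n)}$ processors and depth $O(\log^3 n)$ to $n^{O(\log n)}$ processors and depth $O(\log^2 n)$. In particular, a maximum matching in any graph can be found in deterministic space $O(\log^2 n)$. Any smaller space bound would improve Savitch's theorem.

## 1. Introduction

Datta, Kulkarni, Tewari and Vinodchandran [DKTV] bounded the space complexity of matching in bipartite graphs of bounded genus. They replaced the random weights of the Isolation Lemma [MVV] by explicit ones. Two general questions lie behind their work: how far can isolation be derandomized, and how much space does matching need? We study both without assuming bipartiteness or an embedding.

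In *linear matroid parity* we are given pairs of vectors $(a_e,b_e)$ in $\mathbb F^n$, for $e\in[m]$. A *parity base* is a set of pairs whose vectors form a basis. Perfect matching is the case where $a_e,b_e$ are the unit vectors of the endpoints of edge $e$. Linear matroid intersection is another special case.

### Best previous results

* **Bipartite graphs.** Fenner, Gurjar and Thierauf [FGT] isolate a perfect matching with $n^{O(\log n)}$ weight functions. Gurjar and Thierauf [GT] extended this to matroid intersection. In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] put bipartite matching and noncommutative rank in NC; see also [KS]. For general graphs and for matroid parity, noncommutative rank captures only the fractional relaxation [OS].
* **General graphs.** Svensson and Tarnawski [ST] isolate with $n^{O(\log^2 n)}$ weight functions, which gives depth and space $O(\log^3 n)$. To my knowledge these bounds have not been improved. Planar graphs are in NC [AV], and general matching is in catalytic logspace [CDKMS].
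* **Linear matroid parity.** The problem is in P [Lov80], even with weights [IK], and its decision version is in RNC [Lov79]. Gurjar, Oki and Raj [GOR] put its fractional relaxation in quasi-NC and left the problem itself open.

### New results

Call $Q$ a *parity polynomial* if
$$Q(Y)=\operatorname{Pf}\Big(A_0+\sum_{e=1}^m Y_e\,(a_eb_e^{\mathsf T}-b_ea_e^{\mathsf T})\Big),$$
where $A_0$ is any alternating matrix of even order. Such a polynomial is multilinear, so its support is a subset of $\{0,1\}^m$. When $A_0=0$, the support is the set of parity bases.

**Theorem 1.** For each $m\ge2$ there is a list $\mathcal W_m$ of $m^{O(\log m)}$ weight vectors in $\mathbb N^m$, with entries $m^{O(\log m)}$ and computable in space $O(\log^2m)$, with the following property. Let $Q\neq0$ be a parity polynomial over any field, and let $c\in\mathbb Z^m$. Let $\mathcal F$ be the set of maximizers of $c$ on $\operatorname{supp}Q$. Then all but a $1/m$ fraction of $\mathcal W_m$ have a unique maximizer on $\mathcal F$.

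**Theorem 2.**

1. On inputs of size $N$, the following problems have uniform Boolean circuits of size $N^{O(\log N)}$ and depth $O(\log^2N)$, and are solvable in deterministic space $O(\log^2N)$:
   * finding a maximum-cost parity base, with costs in unary, over $\mathbb Q$ or a prime field;
   * finding a largest independent set of pairs over the same fields;
   * in any graph, finding a maximum matching, finding an optimal perfect matching with unary costs, and testing whether there is a unique perfect matching.
2. Over every sufficiently large field, parity polynomials in $m$ variables have an explicit hitting set of size $m^{O(\log m)}$.
3. The existence of a parity base over $\mathbb Q$, and hence of a perfect matching, can be decided in $\mathrm{RNC}^2$ with $O(\log^2m)$ random bits.

Perfect matching is NL-hard [CSV], so space $o(\log^2 n)$ would improve Savitch's theorem. I do not prove that general matching is in NC or in SPL.

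### Method

We follow the doubling scheme of [FGT] and measure progress on a laminar family, as in [ST]. There are two new ingredients.

The first replaces the description of the faces of the matching polytope, which is not available for matroid parity. We show that the top-weight part of a parity polynomial is a tree of Pfaffians. If the tree cannot be refined, the linear relations at each node are those of a signed graph (Sections 3 and 4). The proof is an algebraic form of Edmonds' dual updates [Edm]. It draws on ideas from Lovász's min–max theorem [Lov80], Geelen's perturbation arguments [Gee], and combinatorial relaxation [Mur, IK], but does not assume those results.

The second is an invariant on differences of nested sets (Section 5). It lets one weight function perform a doubling step, where [ST] use $O(\log n)$.

## 2. Pfaffian forms

Extending the field does not change supports, so in Sections 2–5 we take $\mathbb F$ algebraically closed. All vector spaces are finite-dimensional.

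### Pure spinors

For a space $V$, give $H(V)=V\oplus V^*$ the quadratic form $q(x,\varphi)=\varphi(x)$, with polar form $\langle\cdot,\cdot\rangle$. A subspace is *isotropic* if $q$ vanishes on it. It is *Lagrangian* if it is isotropic of dimension $\dim V$.

The space $H(V)$ acts on $\bigwedge V$ by $(x,\varphi)s=x\wedge s+\iota_\varphi s$. For a nonzero $s\in\bigwedge V$ and a nonzero functional $\psi$ on $\bigwedge V$, put
$$L(s)=\{\xi:\xi s=0\},\qquad L(\psi)=\{\xi:\psi\circ\xi=0\}.$$
These subspaces are isotropic. We call $s$ or $\psi$ *pure* if its subspace is Lagrangian. For example, given a basis $(e_a)$, the wedge $e_J$ of the vectors indexed by $J$ is pure. Its Lagrangian is spanned by the $e_a$ with $a\in J$ and the $e_a^*$ with $a\notin J$.

We use the following classical facts, which hold in every characteristic [Che].

* **(F1)** $\bigwedge V$ is an irreducible module for the Clifford algebra of $H(V)$.
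* **(F2)** The pure elements are the nonzero elements $c\,x_1\wedge\dots\wedge x_p\wedge\exp\omega$. Here $\omega$ is an alternating matrix and $\exp\omega=\sum_T\operatorname{Pf}(\omega[T])e_T$. Every Lagrangian comes from a pure element. The same statements hold for functionals, viewed in $\bigwedge V^*$.
* **(F3)** For pure $\psi$ and $s$, we have $\psi(s)\ne0$ if and only if $L(\psi)\cap L(s)=0$.
* **(F4)** The pure functionals together with $0$ form a Zariski-closed set, stable under $\psi\mapsto\psi\circ\xi$ for every $\xi\in H(V)$.

By (F2), the pullback of a pure functional along a linear map is pure or zero.

The *support* of $\psi$ in a basis is $\{J:\psi(e_J)\neq0\}$. Given $J$ in the support, compose $\psi$ with the operators $e_a+e_a^*$ for $a\in J$. The result has nonzero constant term, so (F2) gives $\psi(e_{J\triangle T})=\pm\psi(e_J)\operatorname{Pf}(\omega[T])$ for some $\omega$. This implies:

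> **Exchange property.** If $J,J'$ lie in the support of a pure functional, then $J\triangle J'$ splits into pairs $\{a,b\}$ such that each $J\triangle\{a,b\}$ lies in the support.

### Weights

A *graded* space is a direct sum of subspaces indexed by integer *weights*. Equivalently, it has an algebraic action of $\mathbb F^\times$, and its graded subspaces are the invariant ones. Weights add under wedge products, and duals have the opposite weights. Bases of graded spaces are always homogeneous.

For a nonzero functional or multilinear form $\psi$, let $\operatorname{wt}\psi$ be the largest total weight on which it is nonzero. Let $\operatorname{top}\psi$ be its component of that weight. If $\psi$ is pure, so is $\operatorname{top}\psi$, because it is a limit of rescalings of $\psi$.

**Lemma 3.** Let $Z\subseteq H(V)$ be a graded Lagrangian. There are a graded isometry $H(V)\cong H(Z)$ fixing $Z$ and an isomorphism $S:\bigwedge V\to\bigwedge Z$ that commutes with the actions. The map $S$ shifts weights by a constant, and either preserves or reverses the parity of exterior degree.

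Moreover, let $\epsilon$ denote the constant term on $\bigwedge Z$. Then
$$\Psi(t\wedge s)=\epsilon(t\cdot Ss),\qquad t\in\textstyle\bigwedge Z^*,\ s\in\bigwedge V,$$
is a homogeneous pure functional on $\bigwedge(Z^*\oplus V)$.

*Proof.* By (F2) and (F3), some $L(e_J)$ is complementary to $Z$. Identify it with $Z^*$ by the polar form. The map $z_1\wedge\dots\wedge z_p\mapsto z_1\cdots z_pe_J$ commutes with the actions, so it is an isomorphism by (F1). Its inverse $S$ has the stated properties, and $\Psi$ is nonzero and homogeneous.

Let $\xi\in H(V)$ correspond to $(x,\varphi)\in H(Z)$. For $t\in\bigwedge^pZ^*$, the Clifford relations give $(-1)^pt\xi=\xi t-\iota_xt$. Also $\epsilon\circ x=0$. Hence $\Psi\circ\xi=\Psi\circ(\varphi,-x)$, where $(\varphi,-x)\in H(Z^*)$. This gives $2\dim V$ independent elements of $L(\Psi)$, so $\Psi$ is pure. ∎

We will apply $S$ to one summand of a direct sum. It then commutes with the action of the other summands up to sign. These signs affect neither purity nor any subspace that is a direct sum over the summands.

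### The forms

A multilinear form $R$ on $W_1\times\dots\times W_k$ is *Pfaffian* if it is zero or
$$R(u_1,\dots,u_k)=\psi(u_1\wedge\dots\wedge u_k)$$
for a pure functional $\psi$ on $\bigwedge(W_1\oplus\dots\oplus W_k)$. Pfaffian forms are closed under permuting arguments, composing arguments with linear maps, and fixing an argument. By (F2), they are also closed under multiplication by a linear form in a new argument.

**Lemma 4.** The coefficient tensor of a parity polynomial, viewed as a form on $(\mathbb F^2)^m$, is Pfaffian.

*Proof.* Write $A_0$ as a sum of alternating matrices of rank two, and give these extra variables that are later fixed to $1$. So we may assume $A_0=0$. Then $Q$ is the coefficient of $e_1\wedge\dots\wedge e_n$ in $\prod_e(1+Y_e\,a_e\wedge b_e)$.

Let $W_e$ have basis $\alpha_e,\beta_e$. Pull this coefficient functional back along $\alpha_e\mapsto a_e$, $\beta_e\mapsto b_e$, and call the result $\psi_0$. With $\xi_e=\alpha_e+\alpha_e^*$ and $u_e=\alpha_e+Y_e\beta_e$, we have $\xi_eu_e=1+Y_e\,\alpha_e\wedge\beta_e$. Thus
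$$Q=\pm(\psi_0\circ\xi_1\cdots\xi_m)(u_1\wedge\dots\wedge u_m),$$
and (F4) applies. ∎

## 3. The top-weight part of a Pfaffian form

Let $V=\bigoplus_{i\in I}W_i$, where the $W_i$ are nonzero graded spaces. Bases of $V$ are unions of bases of the $W_i$.

A *tree on $I$* has leaf set $I$ and internal degrees at least three. Each internal vertex partitions $I$ into branches. A form on the $W_i$ can be *grouped* at that vertex, that is, viewed as a form with one argument in $\bigotimes_{i\in P}W_i$ for each branch $P$.

**Theorem 5.** Let $R\ne0$ be a Pfaffian form on the $W_i$. Assume that $|I|\ge3$ and all weights are even. There is a tree on $I$ with the following properties.

1. The form $\operatorname{top}R$, grouped at any internal vertex, is Pfaffian.
2. If the tree is a star, there are integers $y_i$ such that, for every $d>0$, the number
$$\#\{i:\operatorname{wt}x_i+y_i=d\}-\#\{i:\operatorname{wt}x_i+y_i=-d\}$$
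is constant over all tuples $x$ of basis vectors with $(\operatorname{top}R)(x)\ne0$.

We first analyse why a Pfaffian form can vanish identically.

### Blossoms

For $C\subseteq I$ write $H_C=\bigoplus_{i\in C}H(W_i)$. For a tuple $u$ of nonzero vectors $u_i\in W_i$, the wedge of the $u_i$ has Lagrangian
$$L(u)=\bigoplus_i\,(\mathbb Fu_i\oplus u_i^\perp),\qquad u_i^\perp\subseteq W_i^*.$$
"Generic $u$" means $u$ in a dense open set on which the finitely many dimensions under discussion are constant. The span of an algebraic family of subspaces is unchanged on passing to a dense subset.

A *blossom* on $C$ is a graded Lagrangian $Z\subseteq H_C$ such that $Z\cap L(u_C)$ is a line for generic $u_C$, and these lines span $Z$. Blossoms have two useful properties.

**(B1)** Let $S$ be the map of Lemma 3 for $Z$. Then $S(\bigwedge_{i\in C}u_i)$ has only odd exterior degrees, and its degree-one part $\kappa(u_C)$ is a multilinear map whose values span $Z$.

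Indeed, write this pure element as in (F2). Its Lagrangian meets $Z$ in the span of $x_1,\dots,x_p$. So generically $p=1$, and $\kappa(u_C)$ spans $Z\cap L(u_C)$.

**(B2)** If each $W_i$ has weights of only one parity, so does $Z$.

Indeed, both $Z$ and $L(u_C)$ split into their even-weight and odd-weight parts. The generic line of intersection lies in one fixed part, and these lines span $Z$.

**Lemma 6.** Let $E\subseteq H_I$ be graded and isotropic. There is a partition of $I$ into sets $C$, with subspaces $Z_C\subseteq H_C$, such that
$$E\cap L(u)\subseteq\bigoplus_CZ_C\quad\text{for generic }u.$$
Each $Z_C$ is either a blossom on $C$, or is $W_i^*$ with $C=\{i\}$.

*Proof.* Put $K(u)=E\cap L(u)$, and let $K_C(u)$ be its projection to $H_C$.

*(a) If $u_C$ varies and the other coordinates stay fixed, the spaces $K_C(u)$ span an isotropic subspace.* Take $k\in K(u)$ and $k'\in K(u')$. They are orthogonal because both lie in $E$. Their components outside $C$ lie in one Lagrangian, so $\langle k_C,k'_C\rangle=0$. Also $q(k_C)=0$.

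*(b) If $\dim K_i\ne1$ generically, then $K_i\subseteq W_i^*$.* Suppose $K_i\not\subseteq W_i^*$, and vary $u_i$. The isotropic span in (a) projects onto $W_i$. Its dimension is at most $\dim W_i$, so this projection is injective. The image of $K_i$ is $\mathbb Fu_i$, hence $\dim K_i=1$.

When $\dim K_i=1$, the kernel of $K\to K_i$ is a hyperplane of $K$. Group these indices into *classes* according to this hyperplane. For each class $C$, the space $K_C$ is a line.

*(c) For a class $C$, the line $K_C(u)$ depends only on $u_C$.* Take $j\notin C$, and obtain $u'$ by replacing $u_j$ with a generic $u_j'$. It suffices to find $k\in K(u)\cap K(u')$ with $k_C\neq0$.

If $\dim K_j\le1$, choose $k$ with $k_j=0$ and $k_C\ne0$. This is possible because $j$ is not in the class $C$.

Otherwise $K_j\subseteq W_j^*$, and the functionals $k\mapsto k_j(u_j')$ on $K(u)$ form a space of dimension at least two. The kernel of a generic one differs from the hyperplane $\{k_C=0\}$. Choose $k$ in that kernel with $k_C\neq0$.

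By (a) and (c), the span $E_C$ of all the generic lines $K_C(u)$ is isotropic. It is graded, since the construction commutes with the action of $\mathbb F^\times$. We now use induction on $|I|$.

*Case 1: $I$ is not a single class.* Apply the induction hypothesis to $E_C$ for each class $C$. For every remaining index $i$, use $W_i^*$, as (b) allows.

*Case 2: $I$ is a single class.* Then $K(u)=E_I\cap L(u)$ is a line. If $E_I$ is Lagrangian, it is a blossom and we are done.

Otherwise, choose a graded hyperplane $E'\supseteq E_I$ in the graded Lagrangian $E_I+(V\cap E_I^\perp)$. Exactly two Lagrangians contain $E'$. One is graded, so the other is too. For every $u$, one of them equals $E'+(L(u)\cap E'^\perp)$, and
$$\dim(L(u)\cap E'^\perp)=1+\dim(L(u)\cap E')\ge2.$$
So one of the two meets the generic $L(u)$ in dimension at least two. Case 1 applies to that Lagrangian, and it contains $K(u)$. ∎

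### A Hall-type obstruction

**Lemma 7.** Suppose each $W_i$ has weights of one parity, and $\psi$ is pure and homogeneous. Let $I=D\sqcup A$. Put $U_i=\mathbb Fu_i$ for $i\in D$ and $U_i=u_i^\perp$ for $i\in A$. Assume that $L(\psi)\cap\bigoplus_iU_i\ne0$ for all $u$.

Then there is a set $C\subseteq I$, whose spaces all have the same parity, with the following property. Let $\eta_i$ be $1$ on $C\cap D$, $-1$ on $C\cap A$, and $0$ elsewhere. Every $J$ in the support of $\psi$ satisfies
$$\eta(J):=\sum_i\eta_in_i(J)<\sum_i\eta_i,$$
where $n_i(J)$ counts the basis vectors of $W_i$ in $J$.

*Proof.* Put $Z_i=W_i$ on $D$ and $Z_i=W_i^*$ on $A$. Choose a minimal $C$ such that $U=\bigoplus_{i\in C}U_i$ meets $L(\psi)$ nontrivially for all $u$. Put $Z=\bigoplus_{i\in C}Z_i$ and $E=L(\psi)\cap Z$.

Fix a generic $u$ and a nonzero $k\in E\cap U$. By minimality, $k_i\neq0$ for every $i\in C$. The even-weight and odd-weight parts of $k$ also lie in $E\cap U$, so $C$ has one parity.

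We claim that $E+U=Z$. Given $z\in Z_i$ with $i\in C$, choose an endomorphism $\nu$ of $Z_i$ with $\nu k_i=z$, and extend it by zero. For generic $t$, the space $(1+t\nu)U$ has the same form as $U$. So the map $U\to Z/E$ induced by $1+t\nu$ has its largest rank at $t=0$. If $\nu k$ were outside $E+U$, the rank would be larger for generic $t$. Thus $z\in E+U$, proving the claim.

Since $E\cap U\ne0$, we get $\dim Z-\dim E<\dim U$. For $J$ in the support, (F3) gives $L(e_J)\cap E=0$, and hence $\dim(L(e_J)\cap Z)<\dim U$. Written out, this is
$$\sum_{C\cap D}n_i(J)+\sum_{C\cap A}(\dim W_i-n_i(J))<|C\cap D|+\sum_{C\cap A}(\dim W_i-1),$$
which is the required inequality. ∎

### Proof of Theorem 5

Let $\psi$ be a pure functional representing $R$.

**Dual solutions.** A *tower* is a rooted forest with leaf set $I$, carrying a graded space and an integer $y_X$ at each node $X$.

* At a leaf $i$, the space is $W_i$ with all weights raised by $y_i$.
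* At an internal node $X$, the space $W_X$ is a blossom on the spaces of its children, with all weights raised by $y_X\ge0$. A node may have just one child.

The tower is *strict* if $y_X\ge1$ at every internal node. By (B2), each space in a tower has weights of one parity.

At each internal node fix a map $S_X$ from Lemma 3, and let $\gamma_X$ be its weight shift before raising by $y_X$. Define
$$\delta_i=y_i,\qquad\delta_X=\gamma_X+y_X+\sum_{c\text{ child of }X}\delta_c.$$
Transport $\psi$ along the maps $S_X$ to a pure functional $\psi^*$ on the exterior algebra of the sum of the root spaces. The *cost* of the tower is the integer
$$\operatorname{wt}\psi^*-\sum_{X\text{ root}}\delta_X.$$
Adding or deleting an internal root with $y_X=0$ does not change the cost.

**Weak duality.** Take a strict tower and homogeneous vectors $x_i\in W_i$. Put $s_i=\kappa_i=x_i$. At an internal node put $s_X=S_X(\bigwedge_cs_c)$, and let $\kappa_X$ be the degree-one part of $S_X(\bigwedge_c\kappa_c)$.

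By induction, $\kappa_X$ has weight $\delta_X+\sum_{i\text{ below }X}\operatorname{wt}x_i$, where the $x_i$ carry their original weights, and
$$s_X=\kappa_X+\text{terms of larger weight}.$$
Indeed, only odd exterior degrees occur, by (B1) and the parity statement in Lemma 3. Raising by $y_X\ge1$ adds $py_X$ to the weight in exterior degree $p$.

Now $R(x)=\pm\psi^*(\bigwedge_{\text{roots}}s_X)$. So $\operatorname{wt}R$ is at most the cost, and the component of $R$ whose weight equals the cost is
$$\pm(\operatorname{top}\psi^*)\Big(\bigwedge_{\text{roots}}\kappa_X\Big).\tag{1}$$

Strict towers exist, for example the one with no internal nodes. Choose a strict tower of minimum cost. We show that (1) is nonzero, and therefore equals $\operatorname{top}R$.

**Improving the tower.** Suppose (1) vanishes. By (B1) and induction, the values of $\kappa_X$ span $W_X$. Different roots depend on disjoint arguments. Hence $\operatorname{top}\psi^*$ vanishes on every wedge with one vector from each root space. By (F3), $E=L(\operatorname{top}\psi^*)$ meets every $L(u)$ nontrivially.

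Apply Lemma 6 to $E$ and the root spaces. Add each resulting blossom as a new root with $y=0$, and transport $\psi^*$ accordingly. Let $D$ be the set of new roots and $A$ the set of remaining roots.

In the notation of Lemma 7, $L(\operatorname{top}\psi^*)$ meets $\bigoplus U_X$ nontrivially when the vectors at $A$ are generic and those at $D$ are generic values of the maps $\kappa$. Nontrivial intersection means that the wedge of the two Plücker vectors vanishes. The Plücker vectors of $\mathbb Fu$ and $u^\perp$ are linear in $u$, so this condition is multilinear. Since the values of each $\kappa$ span, it holds for all tuples.

Lemma 7 now gives $C$ and $\eta$. Replace $y_X$ by $y_X+\eta_X$ at each root. Internal nodes keep $y_X\ge0$, because only old roots are lowered.

Using the weights before this change, choose $J$ in the support of $\operatorname{top}\psi^*$ with $\eta(J)$ largest. We claim that $J$ maximizes the new weight $\operatorname{wt}+\eta$ over the whole support of $\psi^*$. By the exchange property, it suffices to consider a move from $J$ to a set $J\triangle\{a,b\}$ in the support. Such a move cannot increase $\operatorname{wt}$.

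* If $\operatorname{wt}$ is unchanged, $\eta$ does not increase, by the choice of $J$.
* If $\operatorname{wt}$ drops by one, then $a$ and $b$ have weights of opposite parity. At most one belongs to a space of $C$, so $\eta$ increases by at most one.
* If $\operatorname{wt}$ drops by two or more, $\eta$ increases by at most two.

This proves the claim. The cost therefore changes by $\eta(J)-\sum_X\eta_X<0$. Deleting the internal roots with $y_X=0$ gives a cheaper strict tower, a contradiction.

**The tree.** Join the roots to one new vertex, and put $\operatorname{top}\psi^*$ there. At each internal node put the functional $\Psi$ of Lemma 3, which satisfies $\Psi(\varphi\wedge\bigwedge_cu_c)=\varphi(\kappa(u))$. Formula (1) says that $\operatorname{top}R$ is, up to sign, the contraction along this tree of the Pfaffian forms of these homogeneous pure functionals.

Fix a vertex $v\notin I$, with functional $\psi_v$. Contracting a branch with leaf set $P\subseteq I$ gives a linear map from $\bigotimes_{i\in P}W_i$ to the corresponding argument of $\psi_v$. This map shifts weights by a constant. A branch containing no element of $I$ gives a fixed homogeneous vector. So $\operatorname{top}R$, grouped at $v$, is Pfaffian. Delete the branches containing no element of $I$ and suppress vertices of degree two. This proves part 1.

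Suppose the result is a star with centre $v$. Insert the fixed vector, if there is one, and pull $\psi_v$ back along the branch maps. This represents $\operatorname{top}R$ by a pure functional that is homogeneous once each $W_i$ is shifted by a suitable integer $y_i$.

A two-element exchange within its support preserves total weight. So it either swaps two elements of equal weight, or adds or removes two elements of opposite weight. Both moves preserve the counts in part 2. The exchange property finishes the proof. ∎

## 4. Hierarchies

Let $Q\ne0$ be multilinear in $m\ge2$ variables, with support $\mathcal F\subseteq\{0,1\}^m$. For $w\in\mathbb Z^m$, let $Q_w$ be the sum of its terms of largest $w$-weight. For $U\subseteq[m]$ define:

* $\operatorname{pat}(U)=\{M|_U:M\in\mathcal F\}$, the *patterns* on $U$;
* $\operatorname{Diff}(U)=\{M-M':M,M'\in\mathcal F\text{ agree outside }U\}$;
* $\operatorname{rk}(U)$, the rank of the coefficient matrix of $Q$ with rows $\{0,1\}^U$ and columns $\{0,1\}^{[m]\setminus U}$.

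This rank is invariant under complementation and submultiplicative on disjoint unions. Moreover,
$$|\operatorname{pat}(U)|\le\operatorname{rk}(U)\,|\operatorname{Diff}(U)|.\tag{2}$$
To see this, choose a column basis. Every nonzero row has a nonzero entry in a basis column, and each column has at most $|\operatorname{Diff}(U)|$ nonzero entries.

A *hierarchy* $\mathcal L$ is a laminar family of nonempty subsets of $[m]$ that contains $[m]$ and all singletons. The *parts* of a non-singleton $X\in\mathcal L$ are its children and its *outside* $[m]\setminus X$, which may be empty.

Let $R_X$ be the coefficient tensor of $Q$, viewed as a form with one argument for each part $P$, in a space with basis $\{0,1\}^P$. Call $\mathcal L$ *Pfaffian for $Q$* if every $R_X$ is Pfaffian. Call it *maximal* if, in addition, no larger hierarchy is Pfaffian for $Q$. By Lemma 4, the hierarchy consisting of $[m]$ and the singletons is Pfaffian for every parity polynomial.

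**Lemma 8.** If $\mathcal L$ is Pfaffian for $Q$ and $w\in\mathbb Z^m$, then $Q_w$ has a maximal hierarchy $\mathcal L'\supseteq\mathcal L$.

*Proof.* Apply Theorem 5 to each $R_X$, with weights $2w$. Root the resulting tree at the outside part. Its internal vertices give $X$ and some unions of children of $X$. Adding all these unions gives a hierarchy that is Pfaffian for $Q_w$. Extend it to a maximal one. ∎

**Lemma 9.** If $\mathcal L$ is Pfaffian for $Q$, then $\operatorname{rk}(X)\le2|X|$ for all $X\in\mathcal L$.

*Proof.* This is clear for singletons. So it suffices to show that $\operatorname{rk}(X)\le\rho$, where $\rho\ge1$ is the sum of the ranks of the children.

In $R_X$, restrict each child's argument to a complement of its radical, meaning the space of vectors on which the form vanishes identically. The children's spaces now have total dimension $\rho$, and the rank in the outside argument $W_0$ is unchanged. Let $\psi$ represent the restricted form. Then $E=L(\psi)\cap H(W_0)$ has dimension at least $\dim W_0-\rho$. Below, $s$ is a wedge of one vector from each child.

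Suppose $E$ contains a nonzero $\varphi\in W_0^*$. Choose $v\in W_0$ with $\varphi(v)=1$. For $x\in\ker\varphi$ we have $\psi(x\wedge s)=\psi(\iota_\varphi(v\wedge x\wedge s))=0$. So the rank is at most one.

Otherwise $E$ projects injectively to $W_0$. Each $(x,\varphi)\in E$ gives $\psi(x\wedge s)=0$, because $\iota_\varphi s=0$. So the radical in $W_0$ has codimension at most $\rho$. ∎

For non-singleton $X\in\mathcal L$, introduce one coordinate for each pattern on each part of $X$. For $M\in\mathcal F$, let $\sigma_X(M)$ be the indicator vector of its patterns on these parts. Put
$$T_X=\operatorname{span}_{\mathbb Q}\{\sigma_X(M)-\sigma_X(M'):M,M'\in\mathcal F\}.$$
Call a matrix *graphic* if its entries are $0,\pm1$ and each column has at most two nonzero entries.

**Lemma 10.** If $\mathcal L$ is maximal for $Q$, then every $T_X$ is the kernel of a graphic matrix.

*Proof.* Take an integer vector $f\perp T_X$. Give each pattern $s$ the weight $2f(s)$, and give unused basis vectors weight zero. Then $\operatorname{top}R_X=R_X$. By maximality, the tree of Theorem 5 is a star. Let $y_P$ be the integers it provides.

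Form a matrix with the following rows.

* For each part $P$, take the indicator of its patterns.
* For each $d>0$, take the row with entry $\pm1$ at the patterns $s$, on any part $P$, with $2f(s)+y_P=\pm d$. Omit zero rows.

This matrix is graphic, and $f$ lies in its row space. Each row is constant on $\sigma_X(\mathcal F)$, by Theorem 5, so the row space lies in $T_X^\perp$.

Only finitely many such matrices exist, and their row spaces cover $T_X^\perp$. A rational vector space is not a finite union of proper subspaces. So one row space equals $T_X^\perp$. ∎

## 5. Isolation

A *local vector at $X$* is an integer vector $z\in T_X$ that vanishes on the outside part. Its *length* and *value* are
$$\|z\|=\frac12\sum_{P\text{ child of }X}|P|\sum_{s\in\operatorname{pat}(P)}|z_s|,\qquad v(z)=\sum_sz_s\,s\in\mathbb Z^m,$$
where patterns are extended by zeros. We record three immediate facts.

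* If $z=\sum_Mc_M\sigma_X(M)$, then $v(z)=\sum_Mc_MM$.
* The entries of $z$ on each part sum to zero. So $z$ vanishes on children larger than $\|z\|$, and the entries of $v(z)$ have absolute value at most $\|z\|$.
* If $U$ is a union of children of $X$, every element of $\operatorname{Diff}(U)$ is the value of a local vector supported on those children, of length at most $|U|$.

The next lemma is a version of the checkpoint argument of [FGT, ST].

**Lemma 11.** Let $G$ be a graphic matrix with $k$ columns. Let $\|z\|=\sum_s\ell_s|z_s|$ with all $\ell_s>0$, and let $v$ be a linear map. Suppose $v$ vanishes on all integer kernel vectors of length at most $\lambda$. Then $v$ takes at most $(4k+1)^5$ values on integer kernel vectors of length at most $2\lambda$.

*Proof.* Given such a vector $z$, take $|z_s|$ copies of column $s$, multiplied by the sign of $z_s$. In each row, pair the $+1$ entries with the $-1$ entries. The copies split into paths and cycles, and each of these gives a kernel vector. At most one is longer than $\lambda$, and the others have value zero. So we may assume that $z$ is zero or a single path or cycle, listed in order.

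Mark its first copy, its last copy, and at most three more, so that each run between consecutive marks has length at most $\lambda/2$. For each mark, record its column, its sign and its direction of traversal. There are at most $(4k+1)^5$ records.

The paired entries inside a run cancel, so the record determines the image of each run under $G$. If two vectors have the same record, their corresponding runs differ by kernel vectors of length at most $\lambda$. The two vectors therefore have the same value. ∎

Put $r=2m$. A *shell* of $\mathcal L$ is a set $B\setminus A$ with $B\in\mathcal L$, $A\in\mathcal L\cup\{\emptyset\}$ and $A\subseteq B$. There are at most $r^2$ shells. If $\mathcal L$ is Pfaffian for $Q$, each shell has rank at most $r^2$, by Lemma 9.

Call $(Q,\mathcal L)$ *$\lambda$-good* if $\mathcal L$ is maximal for $Q$ and:

* **(G1)** every shell of size at most $\lambda$ has at most $r^6$ patterns;
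* **(G2)** every local vector of length at most $\lambda$ has value zero.

Both conditions are automatic for $\lambda=1/2$.

**Proposition 12.** Let $(Q,\mathcal L)$ be $\lambda$-good, with $1/2\le\lambda\le m$. There is a set $\mathcal V$ of at most $r^{532}$ nonzero integer vectors, with entries in $[-r,r]$, such that the following holds. If $w\in\mathbb Z^m$ and $w\cdot v\ne0$ for all $v\in\mathcal V$, then $(Q_w,\mathcal L')$ is $2\lambda$-good for some $\mathcal L'$. If also $2\lambda\ge m$, then $Q_w$ has only one term.

*Proof.* **Step 1: every shell of size at most $2\lambda$ has at most $r^{104}$ patterns.**

Call a set *small* if its size is at most $\lambda$. A *slice* is a union of small children of one $X\in\mathcal L$ that omits at most two children and has total size at most $2\lambda$.

A slice $U$ has rank at most $r^3$. By (G1), its children have at most $mr^6$ patterns in total. Restrict the matrix of Lemma 10 to these columns. Then (G2) and Lemma 11 give $|\operatorname{Diff}(U)|\le r^{40}$. By (2), a slice has at most $r^{43}$ patterns.

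Now let $B\setminus A$ be a shell with size in $(\lambda,2\lambda]$.

If $A=\emptyset$, take a minimal member $X\subseteq B$ that is not small. Then $X$ is a singleton or a slice, and $B\setminus X$ is a small shell.

If $A\ne\emptyset$, take the smallest member $X$ with $A\subseteq X\subseteq B$ and $|X\setminus A|>\lambda$. Let $X^-$ be its child containing $A$. The shells $B\setminus X$ and $X^-\setminus A$ are small. At most one other child of $X$ is not small, and it splits as in the case $A=\emptyset$. The remaining children form a slice.

So the shell is a disjoint union of at most three small shells and at most two slices or singletons. It has at most $r^{18+86}=r^{104}$ patterns.

**Step 2: the set $\mathcal V$.** Let $\mathcal V$ consist of the nonzero vectors of two kinds:

* elements of $\operatorname{Diff}(U)$, for shells $U$ of size at most $2\lambda$;
* values of local vectors of length at most $2\lambda$.

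By Step 1, there are at most $r^2r^{208}$ of the first kind. At each $X$, the second kind involves at most $mr^{104}$ columns. So Lemmas 10 and 11 give at most $m\,r^{530}$ of the second kind. The bounds on $\mathcal V$ follow.

Fix $w$ orthogonal to no member of $\mathcal V$. Let $\mathcal F'=\operatorname{supp}Q_w$, and take $\mathcal L'\supseteq\mathcal L$ from Lemma 8.

**Step 3: (G2) for $2\lambda$.** Let $z$ be a local vector of $(Q_w,\mathcal L')$ at $X'$, of length at most $2\lambda$. Write $z=\sum_{M\in\mathcal F'}c_M\sigma_{X'}(M)$ with $\sum c_M=0$.

Let $X$ be the smallest member of $\mathcal L$ containing $X'$. By laminarity, each part of $X$ in $\mathcal L$ lies within a part of $X'$ in $\mathcal L'$. Put $\tilde z=\sum c_M\sigma_X(M)$, using the parts of $\mathcal L$. On each part, $\tilde z$ is obtained from $z$ by restricting patterns and adding the coefficients of those that become equal. So $\tilde z$ is integral, vanishes outside $X'$, and has length at most $\|z\|$.

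Thus $v(z)=v(\tilde z)$ is zero or belongs to $\mathcal V$. But $w$ is constant on $\mathcal F'$, so $w\cdot v(z)=\sum c_M\,(w\cdot M)=0$. Hence $v(z)=0$.

**Step 4: (G1) for $2\lambda$.** Call $U$ *rigid* if no two distinct members of $\mathcal F'$ agree outside $U$. By the choice of $w$, a set of size at most $2\lambda$ is rigid if it is a shell of $\mathcal L$ or a union of children of one member of $\mathcal L$. By (2), a rigid shell of $\mathcal L'$ has at most $r^2$ patterns in $\mathcal F'$.

Let $B\setminus A$ be a nonempty shell of $\mathcal L'$ of size at most $2\lambda$. If $A=\emptyset$, then $B$ is a member of $\mathcal L$ or a union of children of one, so it is rigid.

Suppose $A\neq\emptyset$. If no member of $\mathcal L$ lies strictly between $A$ and $B$, then both are unions of children of the smallest member of $\mathcal L$ containing $B$. So $B\setminus A$ is rigid.

Otherwise, let $X_1$ and $X_2$ be the smallest and largest members of $\mathcal L$ strictly between them. The shells $X_1\setminus A$ and $B\setminus X_2$ are rigid by the previous paragraph. The set $X_2\setminus X_1$ is rigid because it is a shell of $\mathcal L$. Hence $B\setminus A$ has at most $r^6$ patterns.

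Finally, if $2\lambda\ge m$, then $[m]$ is rigid, so $|\mathcal F'|=1$. ∎

### Proof of Theorem 1

Let $h=\lceil\log_2m\rceil+1$, and let $p$ be the least prime above $r^{535}$. For $a\in\{0,\dots,p-1\}$ put $w_a(e)=a^e\bmod p$, as in [KlS]. For each tuple $(a_1,\dots,a_h)$, put in $\mathcal W_m$ the vector
$$W=\sum_{t=1}^h(mp)^{h-t}\,w_{a_t}.$$
The stated size and space bounds are clear. Maximizing $W$ on a subset of $\{0,1\}^m$ is the same as maximizing $w_{a_1},\dots,w_{a_h}$ lexicographically.

By Lemmas 4 and 8, $Q_c$ has a maximal hierarchy, and this pair is $1/2$-good. Choose the $a_t$ independently and uniformly. Apply Proposition 12 with $\lambda=2^{t-2}$ and $w=w_{a_t}$, for $t=1,\dots,h$.

The set $\mathcal V$ in round $t$ is determined before $a_t$ is chosen. For $v\in\mathcal V$, the polynomial $\sum_ev_ea^e$ in $a$ is nonzero modulo $p$. So $w_a\cdot v=0$ for at most $m$ values of $a$. The probability that some round fails is at most $hm\,r^{532}/p<1/m$.

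In the last round $2\lambda\ge m$. So if no round fails, exactly one term remains. ∎

## 6. Proof of Theorem 2

**Hitting sets.** If $W$ has a unique maximizer on $\operatorname{supp}Q$, then $Q(t^{W(1)},\dots,t^{W(m)})$ is nonzero. Its degree is at most $\Delta=m(mp)^h=m^{O(\log m)}$. Take these points for all $W\in\mathcal W_m$ and any $\Delta+1$ distinct values of $t$.

**Few random bits.** Choose $a_1,\dots,a_h$ as above and substitute $Y_e=\prod_ts_t^{w_{a_t}(e)}$. If $Q\ne0$ and no round fails, the result is a nonzero polynomial in $h$ variables of degree $m^{O(1)}$. Evaluate it at random integers of $O(\log m)$ bits and apply the Schwartz–Zippel lemma. Its square is then an integer determinant of polynomial size, computable in $\mathrm{NC}^2$ [Ber]. The total number of random bits is $O(\log^2m)$.

**Finding an optimal parity base.** All parity bases have the same size, so we may assume that the costs $c$ are nonnegative. For each $W\in\mathcal W_m$ in parallel, put $W'=(\Delta+1)c+W$ and compute
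$$D(t)=\det\sum_et^{W'(e)}(a_eb_e^{\mathsf T}-b_ea_e^{\mathsf T}).$$
Also compute the polynomials $D_e(t)$ obtained by omitting the pair $e$. Take as a candidate the set $\{e:\deg D_e<\deg D\}$.

Since $D$ is the square of the Pfaffian, the candidate is the maximizer of $W'$ whenever that maximizer is unique. By Theorem 1, if a parity base exists, some candidate is a parity base of maximum cost. Check each candidate with a determinant, and output the first valid one of largest cost.

**Complexity.** Clear denominators, or lift the entries from the prime field to $\mathbb Z$. Each determinant has degree $N^{O(\log N)}$ and coefficients of $N^{O(1)}$ bits. So its coefficients can be read from its value at $t=2^K$, for a suitable $K=N^{O(1)}$, and then reduced to the prime field if necessary.

As in [FGT], compute this value modulo $N^{O(\log N)}$ primes of $O(\log^2N)$ bits each. Each residue needs one determinant of polynomial size, which has depth $O(\log^2N)$. Modular reduction and Chinese remaindering are in uniform $\mathrm{NC}^1$ in the length of the numbers [HAB]. Here that is also depth $O(\log^2N)$.

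The whole circuit has size $N^{O(\log N)}$ and depth $O(\log^2N)$, and is constructible in space $O(\log^2N)$. It can therefore be evaluated in space $O(\log^2N)$ [Bor].

**The remaining problems.** To find a largest independent set of pairs, pad $n$ to be even and give every input pair cost one. Add all pairs of distinct unit vectors at cost zero. Every independent set of input pairs now extends to a parity base, so an optimal base solves the problem. Graph matching is a special case. Finally, a perfect matching $M$ is unique exactly when deleting any one of its edges leaves no perfect matching, and these tests run in parallel. ∎
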